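\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}

\renewcommand{\o}{\mathcal O}
\newcommand{\p}{\mathbb P}
\newcommand{\q}{\mathbb Q}
\newcommand{\map}{\dashrightarrow}
\newcommand{\simq}{\sim_{\q}}
\newcommand{\ch}{\operatorname{CH}_0}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\ram}{\operatorname{Ram}}
\newcommand{\alb}{\operatorname{Alb}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Nadel vanishing for Witt vectors in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

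Let $X$ be a smooth Fano variety over a perfect field of characteristic $p>0$. Although Kodaira vanishing can fail on $X$, Esnault \cite{esn} proved that
$$
H^i(X,W\o_{X,\q})=0\quad\mbox{for } i>0 .
$$
Over a finite field this gives the congruence $\#X(\mathbb F_q)\equiv 1 \bmod q$.

In characteristic 0, the vanishing of $H^i(X,\o_X)$ is a special case of Nadel's theorem, and its local counterpart says that klt singularities are rational. The latter is false in characteristic $p$; see \cite{tot}. It has been an open problem whether the Witt vector versions of these theorems hold. The local version is called {\it Witt rationality} \cite{be, cr}.

For threefolds and $p>5$, Witt rationality of klt singularities and the congruence for klt Fano varieties were proved by Gongyo, Nakamura and Tanaka \cite{gnt}, and Nadel vanishing by Nakamura and Tanaka \cite{nt}. Hacon and Witaszek obtained Witt rationality for threefolds in small characteristic \cite{hw3} and, assuming resolution, for fourfolds \cite{hw4}. All of these proofs run the minimal model program, which is not known in higher dimensions even if resolution is granted. Esnault's argument does not extend either, since a singular variety can be rationally chain connected and still have Witt vector cohomology. A cycle of rational curves is an example.

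We prove these statements in every dimension and for every $p$, without the minimal model program. The result is conditional in one respect: we assume resolution of singularities, in the form (R) stated in Paragraph \ref{res.say}.

If $V\subset X$ is closed, then $WI_{V}$ denotes the kernel of $W\o_{X,\q}\to W\o_{V,\q}$. In particular, $WI_\emptyset=W\o_{X,\q}$.

\begin{thm}\label{main.thm}
Assume {\rm (R)}. Let $X$ be a normal, quasi-projective variety over a perfect field $k$ of characteristic $p>0$, and $\Delta$ an effective $\q$-divisor such that $K_X+\Delta$ is $\q$-Cartier. Let $\mathcal N\subset X$ be the non-klt locus. Let $g:X\to Z$ be a projective morphism such that $g_*\o_X=\o_Z$ and $-(K_X+\Delta)$ is $g$-nef and $g$-big.
\begin{enumerate}
\item (Nadel vanishing) $Rg_*WI_{\mathcal N}=WI_{g(\mathcal N)}$. Thus $R^ig_*WI_{\mathcal N}=0$ for $i>0$.
\item (Witt rationality) If $(X,\Delta)$ is klt, then $Rf_*W\o_{Y,\q}=W\o_{X,\q}$ for every projective resolution $f:Y\to X$.
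\item (Fano varieties) If $(X,\Delta)$ is klt and $Z=\spec k$, then $H^i(X,W\o_{X,\q})=0$ for $i>0$.
\item (Congruence) If $k=\mathbb F_q$ and $z\in Z(\mathbb F_q)$, then, modulo $q$,
$$
\#(X_z\setminus\mathcal N)(\mathbb F_q)\equiv
\begin{cases}1&\mbox{if } X_z\cap\mathcal N=\emptyset,\\ 0&\mbox{otherwise.}\end{cases}
$$
\end{enumerate}
\end{thm}

Taking $Z=X$ shows that (\ref{main.thm}.2) applies to every klt pair.

The proof is by induction on the dimension, and this forces us to allow negative coefficients. For a $\q$-divisor $\Delta=\sum d_iD_i$ on a smooth variety $Y$ set
$$
S(\Delta):=\sum_{d_i\ge1}D_i,\quad N(\Delta):=\sum_{d_i<0}(-d_i)D_i,\quad G(\Delta):=\sum_{d_i>1}(d_i-1)D_i
$$
and $\Lambda(\Delta):=N(\Delta)-G(\Delta)$. The coefficients of $\Delta+\Lambda(\Delta)$ are those of $\Delta$, truncated to $[0,1]$. If $Y$ is projective, we call $\Delta$ {\it negative} if $-(K_Y+\Delta)$ is ample and $\Lambda(\Delta)$ is not pseudo-effective.

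\begin{thm}\label{neg.thm}
Assume {\rm (R)}. Let $Y$ be a smooth, projective variety over an algebraically closed field of characteristic $p$, and $\Delta$ a negative $\q$-divisor with snc support. Then $S(\Delta)\subset Y$ is an equivalence in the sense of Definition \ref{eq.defn}. In particular, it induces isomorphisms on $\ch\otimes\q$ and on $H^*(-,W\o_\q)$.
\end{thm}

Equivalences are studied in Section 2. Section 3 shows that negativity is inherited by the components of coefficient 1. It uses the inductive extension method of \cite{siu, pau, hm10}, with the trace of Frobenius in place of vanishing theorems, as in \cite{chms}. Section 4 supplies the rational curves. It combines Mori's use of Frobenius \cite{mori} with a finite dimensional model for spaces of arcs \cite{dri} and the change of variables argument of \cite{dl}.

Theorem \ref{neg.thm} is proved in Section 5. Passing through the boundary components one at a time, using adjunction and induction, is the technique of \cite{hm07} and \cite[Thm.10]{k-src}. Theorem \ref{main.thm} is derived in Section 6.

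\section{Equivalences}

In Sections 2--5 the base field $k$ is algebraically closed of characteristic $p$, divisors have rational coefficients, and $\ch$ is tensored with $\q$.

\begin{say}[Resolution]\label{res.say}
Assumption (R) says that the following hold over every perfect field of characteristic $p$.
\begin{enumerate}
\item Every quasi-projective variety has a projective resolution.
\item Let $Y$ be smooth and quasi-projective, $E\subset Y$ an snc divisor and $I\ne0$ an ideal sheaf. Then there is a sequence of blow-ups after which $I$ is the ideal of a divisor whose union with the preimage of $E$ and the exceptional divisors is snc. Each center is smooth and has simple normal crossings with the union of the preimage of $E$ and the earlier exceptional divisors.
\end{enumerate}
For Theorem \ref{main.thm} we need (R) only in dimensions $\le\dim X$, or $\le \dim X+1$ if $Z$ is a point. A proof of resolution for $p$ large relative to the dimension is sketched in \cite{ps}, which also reports a claimed proof for every $p$. We do not rely on these.

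A {\it log resolution} $\sigma:Y'\to Y$ of a smooth variety means a sequence as in (2). The {\it crepant pull-back} $\Delta'$ of $\Delta$ is given by $K_{Y'}+\Delta'=\sigma^*(K_Y+\Delta)$. There is an effective exceptional divisor whose negative is $\sigma$-ample. If $-(K_Y+\Delta)$ is ample, then adding a small multiple of this divisor to $\Delta'$ makes $-(K_{Y'}+\Delta')$ ample and does not change $S(\Delta')$. We refer to this as the {\it small correction}.
\end{say}

\begin{defn}\label{eq.defn}
A {\it theory} is a contravariant functor $h$ from projective $k$-schemes to graded objects of a $\q$-linear abelian category, with $h(\emptyset)=0$ and the following properties.
\begin{enumerate}
\item Let $T_0\subset T$ be closed, $T'\to T$ a morphism that is an isomorphism of reduced schemes over $T\setminus T_0$, and $T'_0$ the preimage of $T_0$. Then there is a functorial long exact sequence
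$$
\cdots\to h^i(T)\to h^i(T')\oplus h^i(T_0)\to h^i(T'_0)\to h^{i+1}(T)\to\cdots
$$
\item $h(T)=h(\p(\mathcal E))$ for every nonzero vector bundle $\mathcal E$ on $T$.
\item $h(T/G)=h(T)^G$ for every action of a finite group $G$.
\end{enumerate}
A morphism is an {\it equivalence} if it induces an isomorphism on every theory, and on $\ch$ over every algebraically closed extension of $k$.

In the situation of (1), the sequence $\ch(T'_0)\to\ch(T')\oplus\ch(T_0)\to\ch(T)\to0$ is exact \cite[1.8.1]{ful}. So $T'\to T$ is an equivalence if $T_0'\to T_0$ is. This and the five lemma give the following.
\begin{enumerate}\setcounter{enumi}{3}
\item If $T_1\cap T_2\subset T_2$ is an equivalence, then so is $T_1\subset T_1\cup T_2$.
\item If $\sigma$ is the blow-up of a smooth center in a smooth variety, then $\sigma^{-1}(T)\to T$ is an equivalence for every projective subscheme $T$.
\item A morphism $\bigcup T'_i\to\bigcup T_i$ that induces equivalences $\bigcap_{i\in I}T_i'\to\bigcap_{i\in I}T_i$ for all $I\ne\emptyset$ is an equivalence.
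\end{enumerate}
\end{defn}

The next lemma is a form of the decomposition of the diagonal \cite{bs}.

\begin{lem}\label{chow.lem}
Let $j:T\to T'$ be a morphism of smooth, projective varieties that is bijective on $\ch$ over every uncountable, algebraically closed extension of $k$. Then $j$ is an equivalence.
\end{lem}

Proof. By specialization and norms, $j$ is bijective on $\ch$ over every extension of $k$.

Fix a theory $h$ and smooth, projective varieties $T_1,T_2$. By (R) and (\ref{eq.defn}.5), every rational map from $T_1$ to a projective variety induces a pull-back on $h$. An effective zero cycle of degree $d$ on $(T_2)_{k(T_1)}$ gives a rational map $T_1\map\sym^dT_2$, hence a map
$$
h(T_2)\stackrel{\sum pr_i^*}{\longrightarrow}h(T_2^d)^{S_d}=h(\sym^dT_2)\to h(T_1).
$$
This is additive in the cycle. After adding a common cycle, two rationally equivalent cycles are joined by a rational map from $T_1\times\p^1$ to a symmetric power. So they give the same map by (\ref{eq.defn}.2).

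The construction is compatible with push-forward in $T_2$. It is also compatible with pull-back in $T_1$, since every point lifts, with the same residue field, to a smooth blow-up.

Now choose $\Gamma\in\ch(T_{k(T')})$ such that $j\circ\Gamma$ is the class of the diagonal. Then $\Gamma\circ j$ is also the class of the diagonal, because the two have the same image under $j_*$. Thus $\Gamma$ gives an inverse of $h(j)$. \qed

\begin{lem}\label{blow.lem}
Let $\Delta$ be a divisor with snc support on a smooth variety $Y$. Let $\sigma:Y'\to Y$ be a log resolution as in {\rm(\ref{res.say}.2)}, with $E\supset\operatorname{Supp}\Delta$, and $\Delta'$ the crepant pull-back. Then $S(\Delta')\cap\sigma^{-1}(T)\to S(\Delta)\cap T$ is an equivalence for every projective $T\subset Y$.
\end{lem}

Proof. We may assume that $\sigma$ is a single blow-up. If the exceptional divisor has coefficient $\ge1$, then the center lies in $S(\Delta)$ and $S(\Delta')=\sigma^{-1}S(\Delta)$, so (\ref{eq.defn}.5) applies. Otherwise the center is not a stratum of $S(\Delta)$. Then every intersection of components of $S(\Delta')$ is a smooth blow-up of the corresponding intersection on $Y$, and (\ref{eq.defn}.5--6) apply. \qed

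\medskip
We also need the following standard quotient; compare \cite{roi} and \cite[Sec.IV.4]{rc}.

\begin{lem}\label{quot.lem}
Let $Y$ be smooth and projective, and $k$ uncountable. There is a dominant map $\pi:Y\map Q$ such that $Q$ is projective and not uniruled and, for general $y\in Y$, the class $[y]\in\ch(Y)$ depends only on $\pi(y)$. Here $Q$ may be a point.
\end{lem}

Proof. Call an irreducible subvariety {\it constant} if all its points have the same class. Constant subvarieties are parametrized by countably many closed subsets of the Chow variety. Choose a covering family of them, of the largest possible dimension, with base $Q$.

Only one member passes through a very general point; otherwise the members meeting a given one would sweep out a larger constant subvariety. So the universal family is purely inseparable over $Y$. Replacing $Q$ by a Frobenius twist gives $\pi$.

Suppose that a rational curve passes through a very general point of $Q$. Choose a curve in $Y$ dominating it. The fibers of the resulting map to $\p^1$ are rationally equivalent. Hence the members over the rational curve sweep out a larger constant subvariety, a contradiction. \qed

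\section{Extension of sections}

\begin{prop}\label{ext.prop}
Let $Y$ be smooth and projective over an affine variety. Let $W+S+B$ be a divisor with snc support and coefficients in $(0,1]$, where $W$ is prime and projective, $S$ is reduced and $\lfloor B\rfloor=0$. Assume that
$$
D:=K_Y+W+S+B\simq N-G,
$$
where $N,G$ are effective, $G$ is supported on $S$, and $N$ contains no stratum of $W+S+\lceil B\rceil$ that lies in $W$.

Then, for $\ell$ sufficiently divisible, there is a very ample divisor $P$ with the following property. For every $u\in H^0(W,\ell D)$ and $m\geq0$, the sections in $u^m\cdot H^0(W,P)$ lift to $Y$.
\end{prop}

Proof. Sums and products of liftable sections are liftable. For $q=p^e$, the trace map
$$
\tr:H^0\bigl(Y,qL+(1-q)(K_Y+W)\bigr)\to H^0(Y,L)
$$
restricts to the trace map of $W$. So the trace of a liftable section is liftable.

Choose $\ell$ such that $\ell B,\ell N,\ell G$ are integral and $\ell D\sim\ell N-\ell G$. Let $s_N,s_G$ be the sections defining $\ell N,\ell G$. Write $\ell(S+B)=\Theta_0+\dots+\Theta_{\ell-1}$, where $\Theta_j$ is reduced and contains $S$. Let $s_j$ define $\Theta_j$. Set
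$$
P_0:=P,\qquad P_{j+1}:=P_j+K_Y+W+\Theta_j,
$$
so that $P_\ell=P+\ell D$. If $P$ is ample enough, then the $P_j$ are very ample and $H^0(W,P)$ is liftable. We can also achieve the following.

\medskip
(\ref{ext.prop}.1) For every $j$ and $a$ there are arbitrarily large $q$ such that every $c\in H^0(W,P_{j+1})$ can be written as
$$
c=\tr\bigl(s_j^{q-1}s_N^ac'\bigr)\quad\mbox{with}\quad c'\in H^0(W,qP_j+K_W+\Theta_j-a\ell N).
$$

Indeed, $N|_W$ contains no stratum of $\Theta_j|_W$. Thus, for some $q_0=p^{e_0}$, the map $\tr(s_j^{q_0-1}s_N\,\cdot\,)$ is a surjection of sheaves, as one sees on monomials in local coordinates. Its $i$th iterate is $\tr(s_j^{q-1}s_N^{a_i}\,\cdot\,)$, where $q=q_0^i$ and $a_i=(q-1)/(q_0-1)$. At each stage the kernel is one fixed sheaf, twisted by $P_{j+1}$ and by a multiple of $P_{j+1}-K_W-\Theta_j-\frac{\ell}{q_0-1}N$. The last divisor is nef if $P$ is ample enough. So, by Fujita vanishing, every stage is surjective on global sections. Since $a_i\to\infty$, we get (\ref{ext.prop}.1).

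\medskip
Let $v\in H^0(W,m\ell D)$. We claim that if $v\cdot H^0(W,P_j)$ is liftable, then so is $v\cdot H^0(W,P_{j+1})$. Since $u\cdot H^0(W,P_0)\subset H^0(W,P_\ell)$, this proves the proposition by induction on $m$.

By Serre vanishing and regularity, there is an $r$ such that $M:=H^0(W,rP_j+K_W+\Theta_j)$ is liftable and
$$
H^0(W,qP_j+K_W+\Theta_j)=H^0(W,P_j)^{q-r}\cdot M\quad\mbox{for every } q\ge r.
$$
Apply (\ref{ext.prop}.1) with $a=rm$. Since $G$ is supported on $\Theta_j$, for large $q$ we can write $s_j^{q-1}=s's_G^a$, where $s'$ is a section on $Y$. Then $vc$ is the trace of
$$
v^qs_j^{q-1}s_N^ac'=s's_N^a\,v^{q-r}\cdot\bigl(v^rs_G^ac'\bigr).
$$
The last factor lies in $H^0(W,qP_j+K_W+\Theta_j)$. So the product lies in
$$
s's_N^a\cdot\bigl(v\cdot H^0(W,P_j)\bigr)^{q-r}\cdot M,
$$
hence it is liftable. \qed

\begin{cor}\label{ext.cor}
Let $Y$ be smooth and projective over an affine variety, and $\Delta$ a divisor with snc support such that $-(K_Y+\Delta)$ is ample. Let $W$ be a projective component of $\Delta$ with coefficient 1.
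\begin{enumerate}
\item Let $M_1\simq\dots\simq M_r$ be effective divisors on $W$ such that $\Lambda(\Delta)|_W-M_1$ is pseudo-effective, and let $H$ be ample on $Y$. Then there are effective divisors $L_i\simq\Lambda(\Delta)+H$, not containing $W$, such that $L_i|_W=U+M_i$, where $U$ is effective and independent of $i$.
\item If $Y$ is projective and $\Delta$ is negative, then $(\Delta-W)|_W$ is negative.
\end{enumerate}
\end{cor}

Proof. Apply Proposition \ref{ext.prop} with $S=S(\Delta)-W$ and $G=G(\Delta)$. Let $N$ be $N(\Delta)$ plus a general member of $|H/2|_\q$. Let $B$ be the part of $\Delta$ with coefficients in $(0,1)$ plus a general member of $|{-}(K_Y+\Delta)+H/2|_\q$. Then $D\simq\Lambda(\Delta)+H/2$.

Since $D|_W-M_1$ is big, for suitable $\ell$ there are $u_i\in H^0(W,\ell D)$ with divisors $\ell(U_0+M_i)$, where $U_0\geq0$. Fix $0\ne c\in H^0(W,P)$ and lift $u_i^mc$ for $m\gg0$. Divide the resulting divisors by $m\ell$, and add to each the same general member of $|H/2-P/m\ell|_\q$. This proves (1).

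Since $\Lambda\bigl((\Delta-W)|_W\bigr)=\Lambda(\Delta)|_W$, the case $M_1=0$ gives (2). \qed

\section{Lowering the degree of curves}

For a smooth curve $C$ and $q=p^e$, let $C_q\to C$ be the $k$-linear Frobenius morphism of degree $q$. We identify the points of $C_q$ and $C$.

\begin{prop}\label{curve.prop}
Let $Y$ be smooth and projective, and $S+B$ a divisor with snc support, where $S$ is reduced and $B,S+B$ have coefficients in $[0,1]$. Assume that $K_Y+S+B+A\equiv N$, where $A$ is ample and $N$ is effective. Let $C$ be a smooth, projective curve and $\phi:C\to Y$ a non-constant morphism whose image is not contained in the support of $S+B+N$. Fix $r\ge1$.

Then there is a constant $\kappa$ with the following property. Let $q=p^e$, and let $c_1,\dots,c_r\in C$ be distinct points that include $\phi^{-1}(S)$. There are a curve $C'$, obtained by attaching trees of rational curves to $C_q$, points $c_i'\in C'$ lying over the $c_i$, and a morphism $\phi':C'\to Y$ such that the following hold.
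\begin{enumerate}
\item $\phi'(c_i')=\phi(c_i)$ for every $i$.
\item $A\cdot\phi'_*C_q\le q\,(N\cdot C)+\kappa$.
\item Say that $c_i$ is {\em retained} if $\phi'$ maps both $C_q$ and the chain joining it to $c'_i$ into $S$. Set $m_i:=\ord_{c_i}\phi^*S$, and choose $\lambda>0$ such that $\lambda A-S$ is nef. Then
$$
\sum_{c_i\ \mathrm{not\ retained}}m_i\le\lambda\bigl(N\cdot C+\kappa/q\bigr).
$$
\end{enumerate}
\end{prop}

Proof. {\it Step 1: Degenerations.} Set $n=\dim Y$. Choose $H$ very ample such that $\phi^*H$ is very ample too. Let $\hat Y:=\spec\bigoplus H^0(Y,mH)$, and let $\hat Y^\circ$ be the complement of its vertex.

Take general $x_0,\dots,x_n,y\in H^0(Y,H)$. Then $x:Y\to\p^n$ is finite, and its ramification divisor $\ram\sim K_Y+(n+1)H$ does not contain $\phi(C)$. The normalization of $k[x,y]$ is $\o(\hat Y)$. Let $F(x,y)$ be the minimal polynomial of $y$. Then $F_y:=\partial F/\partial y$ does not vanish identically on $\phi(C)$, and $F_y\cdot\o(\hat Y)\subset k[x,y]$.

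Choose a form $f\in k[x,y]$, divisible by $F_y$, that vanishes along $\ram+S+B+N$ and at the points $\phi(c_i)$, but not on all of $\phi(C)$.

Let $\phi_q:C_q\to Y$ be the composite. There is a very ample line bundle $\mathcal L$ on $C_q$, of degree $b:=H\cdot C$, with $\mathcal L^q\cong\phi_q^*H$. Let $\mathcal C:=\spec\bigoplus H^0(C_q,\mathcal L^j)$, with vertex $o$. A general section $t$ of $\mathcal L$ gives a map $\mathcal C\to\mathbb A^1$. Its fibers over $t\ne0$ are all equal to $C^\circ:=C_q\setminus(t=0)$. The fiber over 0 is a reduced union of $b$ lines through $o$, with delta invariant $\delta=g(C)+b-1$. Set
$$
\kappa:=nr+(n+2)\delta .
$$

Let $T=\spec k[[s]]\to\mathbb A^1$ be given by a nonzero $t\in sk[[s]]$. Let $\o$ be the completed local ring of $\mathcal C_T$ at $o$; it is normal. A {\it degeneration} is such a $T$ together with a morphism $u:\spec\o\to\hat Y$ satisfying the following conditions.
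\begin{enumerate}
\item[(a)] $f\circ u$ is not a zero divisor modulo $s$, and only $o$ can map to the vertex.
\item[(b)] On the generic fiber, $u(c_i)$ lies over $\phi(c_i)$ and $u^*S\ge\sum qm_ic_i$.
\item[(c)] $n_u(N)\le q(N\cdot C)$.
\end{enumerate}
Here $n_u(E)$ is the degree of $u^*E$ on the generic fiber. The cone over $\phi_q$ is a degeneration.

The normalization of $\o/s$ is $\bar\o=\prod_{j=1}^bk[[z_j]]$. On the $j$th branch we can write $u=z_j^{b_j}\cdot\gamma_j$, where $\gamma_j$ is an arc in $\hat Y^\circ$. Set $w_u(E):=\sum_j\ord_{\gamma_j}E$. In Steps 3--4 we find a degeneration such that
$$
(n+1)\sum b_j+w_u(\ram+S+B)\le n_u(\ram)+q(S\cdot C)+\kappa. \eqno{(\ref{curve.prop}.4)}
$$

{\it Step 2: Inequality {\rm(\ref{curve.prop}.4)} suffices.} Resolve $\spec\o$ so that $u$ induces a morphism $\phi'$ to $Y$, and so that the resolution dominates the total space of $\mathcal L^{-1}$. The exceptional curve $C'$ consists of $C_q$ and trees of rational curves. Let $c'_i$ be the point where it meets the section given by $c_i$. Then (1) follows from (b).

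The divisor of $s$ is $\tilde\beta$ plus the $b$ branches, where $\tilde\beta$ has support $C'$. Set $\beta:=\phi'_*\tilde\beta$. Let $E$ be an effective divisor on $Y$ that does not contain the image of any branch. Intersecting $\phi'^*E$ with the divisor of $s$ gives
$$
E\cdot\beta=n_u(E)-w_u(E).
$$
For a general hyperplane this says that $H\cdot\beta=\sum b_j$. So (\ref{curve.prop}.4) becomes
$$
-K_Y\cdot\beta+w_u(S+B)\le q(S\cdot C)+\kappa .
$$
Since $n_u(S+B)\ge q(S\cdot C)$, we get $-(K_Y+S+B)\cdot\beta\le\kappa$. Therefore
$$
A\cdot\beta\le N\cdot\beta+\kappa\le q(N\cdot C)+\kappa,
$$
which proves (2).

Let $\mathcal D$ be the sum of those connected components of $\phi'^*S$ that contain the section given by a point $c_i$ that is not retained. Such a component does not contain $C_q$. So it lies over $c_i$ and misses the branches. For every component $E$ of $C'$ we have $\mathcal D\cdot E\le\max\{0,S\cdot E\}\le\lambda A\cdot E$. Hence
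$$
q\sum_{c_i\ \mathrm{not\ retained}}m_i\le\mathcal D\cdot\dv(s)=\mathcal D\cdot\tilde\beta\le\lambda A\cdot\beta,
$$
which proves (3).

{\it Step 3: A family of degenerations.} Choose a degeneration $u$ for which
$$
d:=n_u(\dv f)=\operatorname{length}\o/(s,f\circ u)
$$
is minimal. Set $K=k((s))$ and fix $L\gg d$. Let $V\subset\o(\mathcal C_T)$ be a finite free $k[[s]]$-submodule, of rank $v$, that surjects onto $\o/(f\circ u)^3$. We take $V$ so large that $V/sV$ surjects onto the image of $\o$ in $\bar\o/(z^L)$.

Set $D_0:=\sum\max\{1,qm_i\}c_i$. Let $\tilde P$ be the $K$-scheme parametrizing the following data.
\begin{itemize}
\item A divisor $D\ge D_0$ of degree $d$ on $C^\circ_K$.
\item A morphism $\gamma:3D\to\hat Y^\circ$ that satisfies (b), and such that $f\circ\gamma$ vanishes on $D$.
\item A pair $(\xi,\eta)\in V_K^{n+1}\times V_K$ with $\xi\equiv x\circ\gamma \bmod 3D$ and $\eta\equiv y\circ\gamma\bmod 2D$.
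\end{itemize}
Before imposing conditions on $\gamma$, the pairs $(D,\gamma)$ form a smooth scheme of dimension $d-\deg D_0+3d(n+1)$. Condition (b) is given by $nr+q(S\cdot C)$ equations, and it implies that $f\circ\gamma$ vanishes on $D_0$. Vanishing on $D$ takes $d-\deg D_0$ more equations. The congruences take $3d(n+1)+2d$ equations. So, at every point,
$$
\dim\tilde P\ge(n+2)v-2d-q(S\cdot C)-nr .
$$

Our $u$ gives a $K$-point of $\tilde P$, with $D=\dv(f\circ u)$ and $(\xi,\eta)\in V^{n+2}$ congruent to $(x\circ u,y\circ u)$ modulo $(f\circ u)^3$. Take an irreducible component of $\tilde P$ through this point and forget $\gamma$. Let $P$ be the closure of its image in $\operatorname{Hilb}^d(\mathcal C_T/T)\times_T V^{n+2}$.

At our point, the tangent space to the fiber of the forgetful map lies in the kernel of the Jacobian matrix of $x$ acting on $\o_{3D}^{n+1}$. This kernel has dimension $\le n_u(\ram)$. Since $P$ is flat over $T$, its special fiber $P_0$ satisfies, at every point,
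$$
\dim P_0\ge(n+2)v-2d-q(S\cdot C)-nr-n_u(\ram). \eqno{(\ref{curve.prop}.5)}
$$

Let $a_0\in P_0$ be the specialization of our point. The function $f(\xi,\eta)$ vanishes on the universal $D$. By Nakayama's lemma it generates the ideal of $D$ at $(a_0,o)$. Hence it does so at $(a,o)$ for all $a\in P_0$ near $a_0$.

Fix such a closed point $a$. After a finite extension $T'\to T$, lift it to a $T'$-point of $P$ whose generic point comes from a point $(D,\gamma,\xi,\eta)$ of $\tilde P$. By semicontinuity, we can arrange that $(\gamma|_D)^*E$ has length $\le n_u(E)$ for every component $E$ of $\dv f$.

Let $\o'$ be the new completed local ring. Below, $f,F,F_y$ are evaluated at $(\xi,\eta)$. Since $F_y$ divides $f$, Taylor expansion at $\gamma$ shows that $F\in F_yf^2\o'$ on the generic fiber. The quotient $\o'/(F_yf^2)$ is flat over $T'$, so the same holds in $\o'$. By Newton's method there is an $\eta'\equiv\eta\bmod f^2$ such that $F(\xi,\eta')=0$. As $\o'$ is normal, $(\xi,\eta')$ lifts to a morphism $u':\spec\o'\to\hat Y$.

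Every function on $\hat Y$ is a polynomial in $x,y$ divided by $F_y$. So $u'\equiv\gamma$ modulo $f$ on the generic fiber. Thus $u'$ is a degeneration, and $n_{u'}(E)\le n_u(E)$ for every component $E$ of $\dv f$.

By the minimality of $d$, all of these are equalities. In particular, the subscheme $D_a$ is supported at $o$, so $a$ is determined by its coordinates $(\xi,\eta)\in(V/sV)^{n+2}$.

{\it Step 4: The dimension of $P_0$.} Consider the numbers $b_j$ of $u'$ and the orders of its arcs $\gamma_j$ along the components of $\dv f$. They are all $\le d$. So they divide a neighborhood of $a_0$ in $P_0$ into finitely many types. Fix a type. We bound the dimension of the corresponding pairs $(\xi,\eta)$ modulo $z^L$, one branch at a time.

Let $d_j$ be the order of $f\circ u'$ on the $j$th branch, so that $\sum d_j=d$. Let $e_j$ and $w_j$ be the orders of $\gamma_j$ along $\ram$ and $S+B$. We have
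$$
\xi=z^{b_j}x(\gamma_j),\qquad \eta\equiv z^{b_j}y(\gamma_j)\bmod z^{2d_j}.
$$
Since $S+B$ is snc with coefficients $\le1$, the jets $\gamma_j \bmod z^{L-b_j}$ of the given type form a set of dimension $\le(n+1)(L-b_j)-w_j$. For each of them, $\eta$ has $L-2d_j$ free coefficients.

The Jacobian matrix of $x:\hat Y^\circ\to\mathbb A^{n+1}$ along $\gamma_j$ has a kernel of dimension $e_j$ modulo $z^{e_j}$. We can change $\gamma_j$ by $z^{L-b_j-e_j}$ times any element of this kernel. This changes neither $\xi\bmod z^L$, nor the type, nor the condition on $\eta$.

Thus the pairs $(\xi,\eta)$ of the given type lie in a subset of $\bigl(\bar\o/(z^L)\bigr)^{n+2}$ of codimension at least
$$
\sum_j\bigl((n+1)b_j+w_j+e_j+2d_j\bigr).
$$
The image of $(V/sV)^{n+2}$ is a linear subspace of codimension $(n+2)\delta$. So, for some type that occurs,
$$
\dim_{a_0} P_0\le(n+2)v+(n+2)\delta-2d-(n+1)\sum b_j-w_{u'}(\ram+S+B).
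$$
Together with (\ref{curve.prop}.5) and $n_{u'}(\ram)=n_u(\ram)$, this is (\ref{curve.prop}.4) for $u'$. \qed

\begin{say}[Volumes]\label{vol.say}
We use the following facts, valid over an uncountable field of any characteristic. Let $Y$ be smooth and projective of dimension $n$.
\begin{enumerate}
\item A divisor is pseudo-effective if it has nonnegative degree on every curve through a very general point \cite{bdpp}, \cite[2.22]{fl}.
\item Let $L$ be big, and let $mM_m$ be the free part of $|mL|$ on a log resolution. Then $L\cdot M_m^{n-1}\to\vol(L)$ for divisible $m\to\infty$. This is Fujita approximation together with the orthogonality estimate \cite[4.1]{bdpp}; see the proof of \cite[2.22]{fl} for characteristic $p$.
\item Let $S$ be a prime divisor not contained in the augmented base locus $\mathbf B_+(L)$, and $S'$ its birational transform. Then $S'\cdot M_m^{n-1}$ tends to the restricted volume $\vol_{Y|S}(L)$ \cite[Sec.3]{lm}.
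\item In the same situation, let $\mu:=\sup\{x: L-xS\mbox{ is big}\}$. Then $S\not\subset\mathbf B_+(L-xS)$ for $0\le x<\mu$, and $\vol(L)=n\int_0^\mu\vol_{Y|S}(L-xS)\,dx$ \cite[Sec.4.3]{lm}.
\end{enumerate}
\end{say}

\begin{cor}\label{wp.cor}
Let $k$ be uncountable, $Y$ smooth and projective, and $\Delta$ a divisor with snc support and coefficients $\le1$. Let $\pi:Y\to Q$ be a surjection onto a projective variety that is not uniruled, and $M$ the pull-back of a very ample divisor. If $\epsilon>0$ and $-(K_Y+\Delta)-\epsilon M$ is ample, then $\Lambda(\Delta)-\epsilon M$ is pseudo-effective.
\end{cor}

Proof. Set $N=\Lambda(\Delta)$, $B=\Delta+N$, $A=-(K_Y+\Delta)$ and $S=0$. If the claim fails, there is a curve $\phi:C\to Y$ through a very general point such that $N\cdot C<\epsilon M\cdot C$. Take $r=2$, and fix $q$ such that $q(N\cdot C)+\kappa<\epsilon q(M\cdot C)$.

For all but countably many $c\in C$, no rational curve passes through $\pi\phi(c)$. Let $c_1$ be such a point. By bend-and-break \cite[Sec.II.5]{rc}, only finitely many morphisms $C_q\to Q$ of degree $<q(M\cdot C)$ send $c_1$ to $\pi\phi(c_1)$. None of them equals $\pi\phi_q$. So we can choose a second such point $c_2$ that none of them sends to $\pi\phi(c_2)$.

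Now apply Proposition \ref{curve.prop}. By (\ref{curve.prop}.2), the restriction of $\pi\phi'$ to $C_q$ has degree $<q(M\cdot C)$. The trees over $c_1,c_2$ are contracted in $Q$. So this restriction sends $c_i$ to $\pi\phi(c_i)$ for $i=1,2$, a contradiction. \qed

\section{Negative divisors}

We prove Theorem \ref{neg.thm} by induction, over all algebraically closed fields at once. In dimension 0 there are no negative divisors. Throughout this section $Y$ is smooth of dimension $n$, and we assume the theorem in dimension $n-1$.

\begin{lem}\label{segment.lem}
Let $Y$ be projective, and assume that $\Delta_s:=(1-s)\Delta_0+s\Delta_1$ is negative for every $s\in[0,1]$. Let $\Delta_s'$ be the crepant pull-backs on a common log resolution, and set $T_i:=S(\Delta'_i)$. Then $T_0$ and $T_1$ are connected by a chain of inclusions that are equivalences, among divisors lying between $T_0\cap T_1$ and $T_0\cup T_1$.
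\end{lem}

Proof. The push-forward of $\Lambda(\Delta'_s)$ is $\Lambda(\Delta_s)$. So the $\Delta'_s$ are negative after the small correction. Add a small, general, effective divisor supported on the snc divisor. Then the coefficients pass through the value 1 one at a time.

Suppose that $W$ has coefficient 1 in $\Delta'_s$. By (\ref{ext.cor}.2) and induction, $(S(\Delta'_s)-W)\cap W\subset W$ is an equivalence. By (\ref{eq.defn}.4), so is $S(\Delta'_s)-W\subset S(\Delta'_s)$. \qed

\begin{lem}\label{fiber.lem}
Let $Y\stackrel{f}{\to}X\to Z$ be projective morphisms, where $f$ is birational, $X$ is normal and $Z$ is affine. Let $z\in Z$ be a closed point whose fiber $Y_z$ is connected, with $m_z\o_Y=\o_Y(-F)$. Let $\Delta$ be a divisor such that the supports of $\Delta$ and $F$ together are snc, $-(K_Y+\Delta)$ is ample and $N(\Delta)$ is $f$-exceptional.

If $S(\Delta)$ meets $Y_z$, then $S(\Delta)\cap Y_z\subset Y_z$ is an equivalence. Otherwise $Y_z\to z$ is an equivalence.
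\end{lem}

Proof. Since $-F$ is globally generated, $\Delta_t:=\Delta+tF$ satisfies the assumptions for every $t\ge0$. For large $t$ we have $Y_z\subset S(\Delta_t)$. After adding a small, general, effective divisor to $\Delta$, the components of $S(\Delta)$ have coefficient $>1$, and the other components of $F$ reach the coefficient 1 one at a time. Let $W$ reach it at time $t$, and set $\Lambda:=\Lambda(\Delta_t)$.

Fix an ample $H$ on $Y$ and an effective $E$ such that $H+E\sim f^*H_X$ for a Cartier divisor $H_X$. Suppose that for every $\delta>0$ there is an effective $L\simq\Lambda+\delta H$ not containing $W$. Then
$$
L':=L-\Lambda+\delta E\simq\delta f^*H_X .
$$
The push-forward of $L'$ is effective, so $L'$ is effective. Its coefficient along $W$ is $O(\delta)$ as $\delta\to0$.

If a component $F_i$ of $F$ has coefficient $x_i=O(\delta)$ in $L'$, then $(L'-x_iF_i)|_{F_i}$ is an effective divisor of degree $O(\delta)$. So every given prime divisor meeting $F_i$ has coefficient $O(\delta)$. Since $Y_z$ is connected, this holds for every given prime divisor meeting $Y_z$.

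Assume first that $S(\Delta_t)-W$ meets $Y_z$. Then a component of $G(\Delta_t)$ meets $Y_z$, and its coefficient in $L'$ is bounded away from 0. Hence the divisors $L$ cannot exist for small $\delta$. By (\ref{ext.cor}.1), $(\Delta_t-W)|_W$ is negative. By induction and (\ref{eq.defn}.4), adding $W$ to $(S(\Delta_t)-W)\cap Y_z$ is an equivalence.

It remains to consider the first divisor $W$ when $S(\Delta)$ misses $Y_z$. We claim that $W\to z$ is an equivalence. By Lemma \ref{chow.lem}, it is enough to show that $\ch(W)=\q$ when $k$ is uncountable.

Shrink $Z$ so that $S(\Delta_t)=W$, and let $W\map Q$ be as in Lemma \ref{quot.lem}. After blowing up centers in $W$ and making the small correction, we may assume that this map is a morphism. By Corollary \ref{wp.cor}, $\Lambda|_W-\epsilon M$ is pseudo-effective for some $\epsilon>0$.

Let $M_1\in|M|$ be general. By (\ref{ext.cor}.1), for every $\delta$ we can choose $L$ with $L|_W\ge\epsilon M_1$. Let $x$ be the coefficient of $W$ in $L'$. Then $(L'-xW)|_W$ is effective, contains $\epsilon M_1$ and has degree $O(\delta)$. So $M_1=0$ and $Q$ is a point. \qed

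\medskip
The main case of Theorem \ref{neg.thm} is the following.

\begin{prop}\label{plt.prop}
Let $Y$ be projective, $S$ a smooth prime divisor and $B$ an effective divisor not containing $S$. Assume that $S+B$ has snc support and $\lfloor B\rfloor=0$. Let $A$ be ample, and $\alpha$ a real curve class that is nonnegative on effective divisors, with $S\cdot\alpha>0$.

Assume that there is a set $\mathcal E$ of effective divisors, bounded in $N^1(Y)$, such that
\begin{enumerate}
\item $S\not\subset N$ and $N-(K_Y+S+B+A)$ is ample for every $N\in\mathcal E$, and
\item $\inf\{N\cdot\alpha:N\in\mathcal E\}=0$.
\end{enumerate}
Then $S\subset Y$ is an equivalence.
\end{prop}

Proof. If $n=1$, then $Y=\p^1$. So let $n\geq2$. By Lemma \ref{chow.lem}, we may assume that $k$ is uncountable, and we need to show that $i_*:\ch(S)\to\ch(Y)$ is bijective.

Let $\pi:S\map Q$ be as in Lemma \ref{quot.lem}. The assumptions persist if we blow up centers in $S$ as in (\ref{res.say}.2). To see this, pull back $\alpha$, add the negative part of the crepant pull-back of $S+B$ to the pull-back of $N$, make the small correction, and decrease $A$. Since $\ch$ is a birational invariant, we may thus assume that $\pi$ is a morphism.

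{\it Step 1: Choice of curves.} Fix $\lambda$ such that $\lambda A/2-S$ is ample. Let $\delta>0$ be small, choose $N\in\mathcal E$ with $N\cdot\alpha\le\delta$, and set $L:=N+\delta A$. Then $S\not\subset\mathbf B_+(L)$. Intersecting with $\alpha$ shows that the number $\mu$ of (\ref{vol.say}.4) is $O(\delta)$. So there is a rational $x=O(\delta)$ such that $L':=L-xS$ satisfies $S\not\subset\mathbf B_+(L')$ and
$$
\vol(L')\le\vol(L)\le O(\delta)\cdot\vol_{Y|S}(L').
$$
Choose an effective $N'\simq L'$ not containing $S$. For small $\delta$, the divisor $N'-(K_Y+S+B+A/2)$ is ample. Apply (\ref{vol.say}.2--3) and perturb $M_m$ to an ample class. We get a log resolution $Y'\to Y$ and a very ample $H'$ on $Y'$ such that
$$
\lambda N'\cdot H'^{\,n-1}<\tfrac12S'\cdot H'^{\,n-1}.
$$

Let $C\subset Y'$ be a general complete intersection of $n-1$ multiples of $H'$. Apply Proposition \ref{curve.prop} to $C\to Y$, with $N'$ in place of $N$, with $N'-(K_Y+S+B)$ in place of $A$, and with $q\gg0$. By (\ref{curve.prop}.3), more than half of the points of $C\cap S'$ are retained. In particular, $\phi'(C_q)\subset S$.

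{\it Step 2: Surjectivity.} Include among the $c_i$ a point lying over a general $y\in Y$. Then $y$ is joined to $S$ by a chain of rational curves. General points generate $\ch(Y)$, so $i_*$ is surjective.

If $Q$ is a point, then $\ch(S)=\q$ and we are done.

{\it Step 3: Injectivity when $\dim Q=1$.} We may take $Q$ smooth. Then $\ch(S)=\ch(Q)$. So $\alb(S)$ is isogenous to the Jacobian of $Q$, and the degree 0 part of $\ch(S)$ is $\alb(S)(k)\otimes\q$. By Step 2, $\alb(S)\to\alb(Y)$ is surjective. It is therefore enough to show that $\dim\alb(Y)\ge g(Q)$.

Let $\Sigma\subset Y'$ be a general complete intersection of $n-2$ members of $|H'|$. Take for $C$ the geometric generic member of a general Lefschetz pencil of large degree on $\Sigma$. Then each fiber of $S'\cap\Sigma\to Q$ contains fewer than half of the points of $C\cap S'$. Rational curves in $S$ are contracted by $\pi$, so $\pi\phi'(c_i)=\pi\phi(c_i)$ at every retained point. Hence $\pi\phi':C_q\to Q$ is not constant.

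Thus $H^1(Q,\q_\ell)$ embeds in the largest subspace of $H^1(C,\q_\ell)$ on which the monodromy acts through a finite group. The local monodromies are unipotent \cite[Exp.XV, XVIII]{sga} and $\p^1$ is simply connected. So the action on this subspace is trivial. The invariant subspace is $H^1(\Sigma,\q_\ell)=H^1(Y,\q_\ell)$, which gives the required inequality.

{\it Step 4: A volume estimate when $\dim Q\ge2$.} We claim that there is a $c>0$ such that
$$
\vol(tN+A/2)\ge ct^2\quad\mbox{for every } N\in\mathcal E \mbox{ and } t>0. \eqno{(\ref{plt.prop}.3)}
$$
Let $M$ be the pull-back to $S$ of a very ample divisor on $Q$. Fix $\epsilon>0$ such that $A|_S-\epsilon M$ is ample. Fix an admissible flag $Y\supset S\supset\cdots$, and use it to form Okounkov bodies \cite{lm}.

The flag valuation of $S$ takes at least a constant times $j^2$ values on $|jM|$, all in a ball of radius $O(j)$. So there are effective $M_1,M_2,M_3\simq M$ whose values are not collinear.

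Given $N$, let $\Delta'$ be the crepant pull-back of $S+B-N$ to a log resolution, with the small correction. Let $S'$ be the birational transform of $S$. Corollary \ref{wp.cor} applies to $(\Delta'-S')|_{S'}$, with our fixed $\epsilon$. So $\Lambda(\Delta')|_{S'}-\epsilon M$ is pseudo-effective.

Apply (\ref{ext.cor}.1) to the $\epsilon M_i$ and push forward to $Y$. The push-forward of $\Lambda(\Delta')$ is $\le N$. Hence, for every $\delta>0$, there are effective $L_i\simq N+\delta A$, not containing $S$, such that $L_i|_S-\epsilon M_i$ is independent of $i$.

So the Okounkov body of $N+\delta A$ contains a translate of a fixed triangle. The body of $N+2\delta A$ contains the sum of this triangle and $\delta$ times the body of $A$. Its volume is thus at least a constant times $\delta^{n-2}$. Taking $\delta=1/(4t)$ gives (\ref{plt.prop}.3).

{\it Step 5: Injectivity when $\dim Q\ge2$.} Take a general linear projection $Y\map\p^{n-1}$. Let $K$ be the algebraic closure of $k(\p^{n-1})$, and let $C\subset Y_K$ now be the closure of the geometric generic fiber. It is a smooth curve. The points of $C\cap S$ lie over the generic point of $S$, so they are not on any $N\in\mathcal E$.

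Vanishing to order $nm$ along $C$ imposes at most $c'(1+t)m^n$ conditions on the sections of $m(tN+A/2)$, for $m\gg0$. Since $\mathcal E$ is bounded, $c'$ is independent of $N$ and $t$. By (\ref{plt.prop}.3), we can fix $t$ such that, for every $N\in\mathcal E$, there is an effective $\Gamma\simq tN+A/2$ on $Y_K$ with multiplicity $\ge n$ along $C$.

Choose $\theta>0$ such that $A/2-\theta S$ is ample. Then choose $N$ such that $(1+t)N\cdot\alpha<\theta S\cdot\alpha$. Set
$$
\Delta_s:=(1+\theta)S+B-N+s(\Gamma-tN)\quad\mbox{for } s\in[0,1].
$$
Then $-(K_Y+\Delta_s)$ is ample and $\Lambda(\Delta_s)\le(1+t)N-\theta S$. So every $\Delta_s$ is negative.

Apply Lemma \ref{segment.lem} on a log resolution $\sigma$ that also principalizes the ideals of $C$ and of the points of $C\cap S$. Both $T_0$ and $T_1$ contain the birational transform $S'$ of $S$. Moreover $\sigma(T_0)=S$ and $\sigma(T_1)\supset C$. We get a homomorphism
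$$
\rho:\ch(T_1)\cong\ch(T_0)\stackrel{\sigma_*}{\longrightarrow}\ch(S)
$$
that agrees with $\sigma_*$ on $S'$. It is defined over every algebraically closed extension of $K$. It is built from push-forwards and their inverses, so it commutes with specialization.

Let $y\in C\cap S$. Since $\Delta_1$ is effective near $y$, Lemma \ref{fiber.lem} applies to $\sigma$ over an affine neighborhood of $y$. It gives
$$
\ch\bigl(T_1\cap\sigma^{-1}(y)\bigr)=\ch\bigl(\sigma^{-1}(y)\bigr)=\q .
$$
So $\rho$ sends every point of $T_1$ over $y$ to $[y]$.

The algebraic closure of $K(C)$ is also an algebraic closure of $k(Y)$. Take a point of $T_1$ over the geometric generic point of $C$, and apply $\rho$. By the above, the resulting class specializes to the diagonal point of $S$ at every place extending $\ord_S$. The same holds for its conjugates over $k(Y)$.

Their average is a class in $\ch(S_{k(Y)})$. It defines a correspondence from $Y$ to $S$ whose restriction to the generic point of $S$ is the diagonal. This correspondence is a left inverse of $i_*$. \qed

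\begin{say}[Proof of Theorem \ref{neg.thm}]
Set $S=S(\Delta)$, $\Lambda=\Lambda(\Delta)$, $\Theta=\Delta+\Lambda$ and $A=-(K_Y+\Delta)$. Then $\Lambda=K_Y+\Theta+A$.

There is a real $\tau>0$ such that $\Lambda+\tau A$ lies on the boundary of the pseudo-effective cone. Let $\alpha\neq0$ be a curve class that is nonnegative on this cone and zero on $\Lambda+\tau A$. Then $\Lambda\cdot\alpha<0$. So some component $S_1$ of $G(\Delta)$ has $S_1\cdot\alpha>0$.

Fix $0<\eta\ll\theta\ll1$ and set $B_1:=\Theta-S_1-\eta(S-S_1)$. For rational $t>\tau$ write
$$
\Lambda+tA\simq N+xS_1,
$$
where $N$ is effective, $S_1\not\subset N$ and $x\ge0$. Both $x$ and $N\cdot\alpha$ tend to 0 as $t\to\tau$. Furthermore,
$$
N-(K_Y+S_1+B_1)\simq(1+t)A+\eta(S-S_1)-xS_1 .
$$
So Proposition \ref{plt.prop} applies to $S_1$, $B_1$ and $A/2$. Thus $S_1\subset Y$ is an equivalence.

Take $t$ close to $\tau$, and set $\Delta_0:=\Delta$ and $\Delta_1:=(1+\theta)S_1+B_1-N$. Then $-(K_Y+\Delta_1)$ is ample, and
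$$
\Theta-\Delta_1=N+\eta(S-S_1)-\theta S_1
$$
is negative on $\alpha$. So is $\Theta-\Delta_0=\Lambda$. Since $\Lambda(\Delta_s)\le\Theta-\Delta_s$, every divisor $\Delta_s$ on the segment is negative.

Apply Lemma \ref{segment.lem}. Here $T_0$ maps to $S$, and $T_1$ maps to $S_1$ because $(Y,B_1)$ is klt. By Lemma \ref{blow.lem}, $T_0\to S$ is an equivalence. All divisors of the chain map to $S$, so $T_1\to S$ is an equivalence too. In the sequence
$$
T_1\to S_1\to S\to Y
$$
both composites of two consecutive arrows are equivalences. Hence all three arrows are equivalences. \qed
\end{say}

\section{Applications to Witt vector cohomology}

Now $k$ is any perfect field of characteristic $p$.

\begin{say}[Witt vectors give theories]\label{witt.say}
We use the following results of \cite[2.1, 2.4]{bbe}. The sheaf $W(I)_\q$ depends only on the radical of the ideal $I$. If $\sigma:X'\to X$ is proper and an isomorphism outside the zero set of $I$, then
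$$
W(I)_\q=R\sigma_*W(I\o_{X'})_\q. \eqno{(\ref{witt.say}.1)}
$$

Let $V$ be a $k$-variety and $K=k(V)$. For a projective $K$-scheme $T$, choose a projective model $a:\mathcal T\to V$. For a dense open $U\subset V$, let $I$ be the ideal of $V\setminus U$ and set
$$
h^i_U(T):=R^ia_*W(I\o_{\mathcal T})_\q .
$$
By (\ref{witt.say}.1), any two models give the same sheaf for all sufficiently small $U$. So $h_U$ is a functor, with values in families of sheaves indexed by $U$, modulo the families that vanish for all sufficiently small $U$.

Property (\ref{eq.defn}.1) follows by applying (\ref{witt.say}.1) to the product of $I$ and the ideal of the closure of $T_0$. For (\ref{eq.defn}.2), choose a model to which $\mathcal E$ extends as a vector bundle. If $\sigma$ is the bundle projection, then $R\sigma_*\sigma^*J=J$ for every ideal $J$, and the claim follows from the Verschiebung filtration. Property (\ref{eq.defn}.3) holds since $W(J)^G=W(J^G)$ and taking invariants is exact over $\q$. Finally, $h_U$ is invariant under finite universal homeomorphisms, because Frobenius is invertible on $W(J)_\q$.

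A projective scheme $T$ over $\bar K$ is defined over every sufficiently large finite normal extension $K'/K$, and we can view $T_{K'}$ as a $K$-scheme. Consider the family of the $h_U(T_{K'})$, indexed by the pairs $(K',U)$. We work modulo the families that vanish when $K'$ is large and then $U$ is small. This is a theory over $\bar K$. When $V$ is a point and $k=\bar k$, it is $H^*(T,W\o_\q)$.

Taking invariants under $\operatorname{Aut}(K'/K)$ gives the following.

\medskip
(\ref{witt.say}.2) If a morphism $T'\to T$ of projective $K$-schemes becomes an equivalence over $\bar K$, then $h_U(T)\cong h_U(T')$ for all sufficiently small $U$.
\end{say}

\begin{say}[Proof of Theorem \ref{main.thm}]
Let $f:Y\to X$ be a log resolution, and write $K_Y+\Delta_Y=f^*(K_X+\Delta)$. Set $S:=S(\Delta_Y)$ and $a:=g\circ f$. Then $f(S)=\mathcal N$.

Let $z$ be a geometric point of $Z$. We claim that $S_z\subset Y_z$ is an equivalence if $S_z\neq\emptyset$, and that otherwise $Y_z\to z$ is an equivalence.

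After extending the base field and shrinking $Z$, we may assume that $k$ is algebraically closed, $Z$ is affine and $z$ is a closed point. If $Z$ is a point, take the product of everything with $\mathbb A^1$. There is an effective $E$ such that $-(K_Y+\Delta_Y)-\epsilon E$ is ample for $0<\epsilon\ll1$. Take a log resolution of $Y$ that principalizes $E$ and $m_z$. Lemma \ref{fiber.lem} applies to the crepant pull-back of $\Delta_Y+\epsilon E$, with the small correction. By Lemma \ref{blow.lem} and (\ref{eq.defn}.5), the claim follows.

Next we show that, for every closed $V\subset Z$, the natural map
$$
WI_{V\cap a(S)\subset V}\to Ra_*WI_{S\cap Y_V\subset Y_V} \eqno{(*)}
$$
is an isomorphism. We use Noetherian induction. Let $\zeta$ be a generic point of $V$. Let $U\subset V$ be a small irreducible open neighborhood of $\zeta$ that is either contained in $a(S)$ or disjoint from it. By induction, $(*)$ holds for $V\setminus U$. So it is enough to compare the kernels of the restriction maps from $V$ to $V\setminus U$ on the two sides.

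If $U\subset a(S)$, the kernel on the left is 0. The one on the right has no higher or ordinary direct images, because $h_U(Y_\zeta)\to h_U(S_\zeta)$ is an isomorphism by the claim and (\ref{witt.say}.2). If $U$ is disjoint from $a(S)$, the map between the kernels is $h_U(\zeta)\to h_U(Y_\zeta)$. This is an isomorphism for the same reason. Thus $(*)$ holds.

We can also apply $(*)$ with $X$ in place of $Z$, to the closed subset $X_V$. Combining the two statements gives
$$
Rg_*WI_{\mathcal N\cap X_V\subset X_V}=WI_{g(\mathcal N)\cap V\subset V}. \eqno{(**)}
$$
For $V=Z$ this is (\ref{main.thm}.1), and (\ref{main.thm}.3) is a special case.

If $(X,\Delta)$ is klt, then $(*)$ over $X$ gives (\ref{main.thm}.2) for log resolutions. An arbitrary projective resolution $Y_0$ is dominated by a log resolution $Y$. Applying the same statement to $Y\to Y_0$ proves (\ref{main.thm}.2) in general.

Finally, take $V=\{z\}$ in $(**)$. It says that the compactly supported Witt vector cohomology of $X_z\setminus\mathcal N$ is that of a point if $X_z\cap\mathcal N=\emptyset$, and is 0 otherwise. By \cite[1.1]{bbe}, this cohomology is the part of slope $<1$ of rigid cohomology with compact supports. The Lefschetz trace formula now gives (\ref{main.thm}.4). \qed
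\end{say}

\end{document}
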